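\documentclass[english]{article}
\usepackage{amsmath,amssymb,amsthm,euscript,enumitem,fullpage,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}
\setlist[enumerate,1]{label=(\arabic*)}

\def\on{\operatorname}
\def\A{{\EuScript A}}
\def\B{{\EuScript B}}
\def\E{{\EuScript E}}
\def\G{{\EuScript G}}
\def\M{{\EuScript M}}
\def\P{{\EuScript P}}
\def\O{{\mathcal O}}
\def\Gm{{\mathbb G}_m}
\def\Ga{{\mathbb G}_a}
\def\LL{{\mathbb L}}
\def\TT{{\mathbb T}}
\def\VV{{\mathbb V}}
\def\CC{\on{CC}}
\def\HH{\on{HH}}
\def\Hom{\on{Hom}}
\def\End{\on{End}}
\def\Sym{\on{Sym}}
\def\Spec{\on{Spec}}
\def\Perf{\on{Perf}}
\def\DR{\on{DR}}
\def\tr{\on{tr}}
\def\ch{\on{ch}}
\def\cl{{\rm cl}}
\def\add{{\rm add}}
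\def\lra{\longrightarrow}
\DeclareMathOperator*{\colim}{colim}

\title{Calabi-Yau structures from shifted symplectic structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a converse to the construction of shifted symplectic structures from noncommutative
Calabi-Yau structures. Our main result is that a proper differential graded category in
characteristic zero is Calabi-Yau if and only if its moduli stack of objects is shifted symplectic,
and that the space of Calabi-Yau structures is equivalent to the space of symplectic structures
compatible with direct sums. The same holds for relative Calabi-Yau structures and Lagrangian
structures. As an application, we determine the morphisms of smooth projective varieties for which
pullback of perfect complexes is Lagrangian.
\end{abstract}

\tableofcontents

\section{Introduction}

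Let $k$ be a field of characteristic $0$ and let $X$ be a smooth projective variety of dimension $n$
with a volume form. For every perfect complex $E$ on $X$, Serre duality gives a perfect pairing
\begin{equation}\label{eq:serre}
	\End(E) \otimes \End(E) \lra k[-n], \qquad x \otimes y \mapsto \int_X \tr(xy).
\end{equation}
Mukai \cite{mukai} found that for $n=2$ these pairings define a symplectic form on the moduli space
of simple sheaves. In general they underlie a $(2-n)$-shifted symplectic structure on the derived
stack of perfect complexes \cite{ptvv}.

The construction only depends on the dg category $\Perf(X)$. Let $\A$ be any dg category which is
{\em proper}, meaning that its morphism complexes are perfect. Its moduli stack of objects is
\[
	\M_\A: R \mapsto (\Perf_{\A \otimes R})^{\simeq}.
\]
If $\A$ is also smooth, this is the locally geometric stack of To\"en and Vaqui\'e \cite{tva}. The
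integral in \eqref{eq:serre} is replaced by a functional on the Hochschild complex $\CC(\A)$.

\begin{defi}[\cite{ks,bd1}]
	An $n$-dimensional {\em right Calabi-Yau structure} on $\A$ is a morphism
	$\alpha: \CC(\A)_{S^1} \to k[-n]$ such that, for all objects $a,b$, the pairing
	\begin{equation}\label{eq:pairing}
		\A(a,b) \otimes \A(b,a) \lra \CC(\A) \lra k[-n]
	\end{equation}
	is perfect.
\end{defi}

Brav and Dyckerhoff \cite{bd1} study these structures together with the {\em left} Calabi-Yau
structures on smooth dg categories, and the relative versions of both. For smooth and proper
categories the left and right notions are exchanged by Morita duality. Calabi-Yau structures induce
shifted symplectic structures on moduli of objects, and relative Calabi-Yau structures induce
Lagrangian structures. This was sketched in \cite[5.3]{toen} and proved in \cite{bd2}; see also
\cite{yeung,huynh}. Accordingly, \cite{bd1} proposes to regard Calabi-Yau structures as the
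noncommutative counterpart of shifted symplectic geometry.

In this work we show that, for proper categories, the passage from algebra to geometry can be
reversed. The stack $\M_\A$ is a commutative monoid under direct sum, and the symplectic forms above
are compatible with this structure in the following sense.

\begin{defi}\label{defi:additive}
	An {\em additive} $m$-shifted closed $p$-form on $\M_\A$ is a morphism of commutative monoids
	from $(\M_\A, \oplus)$ to the stack of $m$-shifted closed $p$-forms. An {\em additive
	symplectic structure} is an additive closed $2$-form whose underlying $2$-form is
	nondegenerate.
\end{defi}

The following is our main result.

\begin{thm}\label{thm:main}
	Let $\A$ be a proper dg category and let $n \in \mathbb Z$.
	\begin{enumerate}
		\item The Chern character is an equivalence of spaces
		\[
			\left\{ \begin{array}{c} \text{$n$-dimensional right}\\
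			\text{Calabi-Yau structures on $\A$} \end{array} \right\}
			\overset{\simeq}{\lra}
			\left\{ \begin{array}{c} \text{additive $(2-n)$-shifted}\\
			\text{symplectic structures on $\M_\A$} \end{array} \right\}.
		\]
		\item Every $(2-n)$-shifted symplectic structure on $\M_\A$, additive or not, determines a
		canonical $n$-dimensional right Calabi-Yau structure on $\A$. This makes the space of
		Calabi-Yau structures a retract of the space of all symplectic structures.
		\item If some open and closed substack of $\M_\A$ with a $k$-point admits a $(2-n)$-shifted
		symplectic structure, then $\A$ admits an $n$-dimensional right Calabi-Yau structure.
	\end{enumerate}
\end{thm}

A symplectic form on $\M_\A$ is only required to be natural with respect to isomorphisms, and its
closure data refer to the de Rham differentials of commutative rings. The theorem extracts from it a
duality which is natural with respect to all morphisms, together with the full circle-equivariance
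data. The same is true for functors.

\begin{thm}\label{thm:relative}
	Let $f: \A \to \B$ be a functor of proper dg categories. The following spaces are equivalent:
	\begin{enumerate}
		\item the space of $n$-dimensional relative right Calabi-Yau structures on $f$ which
		restrict to a Calabi-Yau structure on $\B$,
		\item the space of pairs consisting of an additive $(3-n)$-shifted symplectic structure on
		$\M_\B$ and an additive Lagrangian structure on $\M_\A \to \M_\B$.
	\end{enumerate}
	They are canonically a retract of the space of all such pairs, additive or not.
\end{thm}

As an application, consider a smooth projective variety $Y$ and a smooth closed subvariety
$X \subsetneq Y$. If $X$ is an anticanonical divisor, then restriction of perfect complexes is
Lagrangian \cite{calaque}. We show that this is the only case in which it is Lagrangian for any
symplectic structure of any degree.

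To prove these results we need to control arbitrary differential forms on $\M_\A$. A tangent vector
at $E$ is a shifted endomorphism $x$ of $E$, so the traces $\tr(x^j)$ are $j$-forms with values in
$\CC(\A)$. We show that every form is uniquely a polynomial in these, with functions as
coefficients. Put
\begin{equation}\label{eq:phi}
	\Phi_p(\A) = \bigoplus_{m_1 + 2m_2 + \dots = p} \; \bigotimes_{j \ge 1} \Sym^{m_j} \CC(\A),
\end{equation}
and write $\Omega^p$ and $\Omega^{p,\cl}$ for the complexes of $p$-forms and of closed $p$-forms.

\begin{thm}\label{thm:forms}
	Let $\A$ be a proper dg category and let $p \ge 1$. There are natural equivalences
	\begin{enumerate}
		\item $\Hom_k(\Phi_p(\A), \O(\M_\A)) \simeq \Omega^p(\M_\A)[p]$,
		\item $\Hom_k(\CC(\A)_{S^1}, k) \simeq \Omega^{p,\cl}_{\add}(\M_\A)[p]$.
	\end{enumerate}
\end{thm}

We do not compute the algebra of functions $\O(\M_\A)$, and the results above do not depend on it.
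Our methods need characteristic $0$. For categories of finite type which are not proper we obtain
only a partial converse, and Example \ref{exa:higman} shows that the full converse is false for them.

We comment on related work. The principle that a noncommutative structure should induce its
commutative namesake on moduli of representations is due to Kontsevich and Rosenberg \cite{kr}. The
prototype for a converse is the theorem of Loday--Quillen and Tsygan \cite{lq,tsygan}. Its
descendants include the computation of stable representation homology of augmented algebras
\cite{br} and of the tangent complex of K-theory \cite{hennion}. These results are based at an
augmentation or are infinitesimal, whereas Theorem \ref{thm:forms} concerns global forms on the whole
stack. The closest result to Theorem \ref{thm:main} that we know is due to Pridham \cite{pridham},
who relates Calabi-Yau structures to bisymplectic structures on moduli functors defined on
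noncommutative test algebras. Here we only use commutative test algebras. The Betti cohomology of
$\M_\A$ is studied by Blanc \cite{blanc} and Gross \cite{gross}, and we borrow from that subject the
degeneration of an extension to a direct sum. Our use of weights is modelled on the theory of windows
\cite{hl}. The complexes \eqref{eq:phi} also describe the Hochschild homology of the symmetric powers
of $\A$ \cite{abl}.

The paper is organized as follows. Section \ref{sec:moduli} sets up moduli of objects, differential
forms and the Chern character. In Section \ref{sec:forms} we prove Theorem \ref{thm:forms}. Sections
\ref{sec:absolute} and \ref{sec:relative} treat absolute and relative Calabi-Yau structures. The
applications are in Section \ref{sec:app}.

\section{Moduli of objects in differential graded categories}
\label{sec:moduli}

All limits, tensor products and mapping complexes are derived. Complexes are graded cohomologically,
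and $(-)^*$ denotes the $k$-linear dual. We work in the $\infty$-category of small $k$-linear dg
categories up to Morita equivalence, so we may assume $\A = \Perf_\A$. A {\em prestack} is a functor
from finitely presented connective commutative dg $k$-algebras to spaces. Quasi-coherent complexes on
a prestack $X$, and their global sections, are defined as limits over the affine schemes mapping to
$X$. The dual of a perfect complex $N$ is denoted by $N^\vee$.

\subsection{Linear stacks}

A perfect complex $N$ on a prestack $X$ has a total space $\pi: \VV(N) \to X$. Its fiber over
$x \in X(R)$ is the space of sections of $x^*N$. If a torus $T$ acts on a prestack $Z$ and $\G$ is an
equivariant complex, we write $\Gamma(Z,\G)_w = \Gamma(Z/T, \G(-w))$ for the sections of weight $w$.
For $T = \Gm^r$, the {\em total weight} of $w \in \mathbb Z^r$ is the sum of its coordinates.

\begin{lem}\label{lem:linear}
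	Let $T = \Gm^r$, and let $N$ and $\G$ be perfect complexes on $X \times BT$. Assume that $N$ is
	of pure total weight $1$, or of pure total weight $-1$. Then, for every $w$, the natural map
	\[
		\bigoplus_{q \ge 0} \Gamma(X, \Sym^q(N^\vee) \otimes \G)_w \lra \Gamma(\VV(N), \pi^*\G)_w
	\]
	is an equivalence, provided that $\G$ has only finitely many weights.
\end{lem}
\begin{proof}
	Write $T = \Gm \times T'$, where the first factor is the diagonal. Replacing $X$ by
	$X \times BT'$, we may assume $T = \Gm$. We may also assume that $\G$ has a single weight, so
	that at most one summand contributes. Both sides take colimits in $X$ to limits, so we may
	assume that $X$ is affine. As $\G$ is perfect, we may then take $\G = \O$. The statement now says
	that the functions on $\VV(N)$ which are homogeneous of degree $q$ form the complex
	$\Sym^q(N^\vee)$. In characteristic $0$ this is proved in \cite[\S 2.3]{monier}.
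\end{proof}

\subsection{Differential forms}

Let $\DR(R)$ be the Hodge-completed derived de Rham complex of $R$. Its Hodge filtration $F^\bullet$
has graded pieces $\wedge^p \LL_R[-p]$. Following \cite{ptvv}, we put
\[
	\Omega^p(X) = \lim_{\Spec R \to X} \wedge^p \LL_R, \qquad
	\Omega^{p,\cl}(X) = \lim_{\Spec R \to X} F^p \DR(R)[p].
\]
An $m$-shifted (closed) $p$-form is a cocycle of degree $m$ in the respective complex.

\begin{lem}\label{lem:descent}
	If $X$ has a perfect cotangent complex, then $\Gamma(X, \wedge^p \LL_X) \simeq \Omega^p(X)$.
\end{lem}
\begin{proof}
	Consider the prestack $R \mapsto X(R \oplus R[1])$ with its action of $\Gm$. Its formation
	commutes with colimits in $X$. If $\LL_X$ is perfect, then this prestack is $\VV(\TT_X[1])$,
	and by Lemma \ref{lem:linear} its homogeneous functions of degree $p$ are
	$\Gamma(X, \wedge^p \LL_X)[-p]$. Apply this to $X$ and to the affine schemes mapping to $X$.
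\end{proof}

\subsection{The moduli stack}

Let $\A$ be a proper dg category, write $\M = \M_\A$, and let $\E$ be the universal object. For
$a \in \A$, the complexes
\[
	U_a = \Hom(a, \E), \qquad V_a = \Hom(\E, a), \qquad \End(\E)
\]
on $\M$ are perfect. Composition induces an equivalence
\begin{equation}\label{eq:coend}
	\int^{a \in \A} U_a \otimes V_a \overset{\simeq}{\lra} \End(\E),
\end{equation}
where the coend is computed by the bar complex. Indeed, the analogous map to $\Hom(E,E')$ is an
equivalence for $E,E' \in \A$ by the Yoneda lemma, and both sides are exact in $E$ and $E'$.
Composition in the opposite order induces the trace
\[
	\tr: \End(\E) \lra \Bigl(\int^{a} \A(a,a)\Bigr) \otimes \O = \CC(\A) \otimes \O.
\]

\begin{lem}\label{lem:tangent}
	The tangent complex of $\M$ is $\End(\E)[1]$.
\end{lem}
\begin{proof}
	For smooth $\A$ this is in \cite{tva}. In general, let $E \in \M(R)$ and let $R' = R \oplus N$
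	be a split square-zero extension. We have $R' = R \times_{R \oplus N[1]} R$, and perfect
	complexes glue along this square. Hence the deformations $E'$ of $E$, as a functor
	$\A^{\rm op} \to \Perf_{R'}$, form the space underlying $\End(E) \otimes_R N[1]$. It remains to
	see that each $E'$ is a compact $\A \otimes R'$-module. Every module $F$ sits in a triangle
	$F \otimes_{R'} N \to F \to F \otimes_{R'} R$. The outer terms are restricted from
	$\A \otimes R$ and preserve colimits in $F$. On such terms $\Hom(E',-) = \Hom(E,-)$, which
	preserves colimits.
\end{proof}

Combining Lemmas \ref{lem:descent} and \ref{lem:tangent}, we obtain
\begin{equation}\label{eq:forms}
	\Omega^p(\M)[p] \simeq \Hom_{\M}(\Sym^p \End(\E), \O).
\end{equation}

\subsection{The Chern character}

We recall the construction of closed forms from traces \cite{tve2,hss,bd2}. The points of the free
loop stack $L\M$ are objects with an automorphism. The cyclic nerve of the groupoid $\M(R)$ maps to
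the $R$-linear cyclic bar construction of $\Perf_{\A \otimes R}$. Therefore the trace of the
automorphism is an $S^1$-equivariant section of $\CC(\A) \otimes \O$ on $L\M$. Restricting it to
$L \Spec R = \Spec \CC(R)$ for each $\Spec R \to \M$, we obtain an $S^1$-equivariant map
\begin{equation}\label{eq:loops}
	\CC(\A)^* \lra \lim_{\Spec R \to \M} \CC(R).
\end{equation}
The Hochschild--Kostant--Rosenberg theorem \cite{tve1,bzn} identifies $\CC(R)$ with
$\bigoplus_q \wedge^q \LL_R[q]$, the circle acting by the de Rham differential. Hence
$\CC(R)^{S^1} \simeq \prod_p F^p\DR(R)[2p]$. We take fixed points in \eqref{eq:loops} and project
to the $p$th factor to obtain
\[
	\ch_p: (\CC(\A)_{S^1})^* = \CC(\A)^*[[u]] \lra \Omega^{p,\cl}(\M)[p].
\]
This map is natural in $\A$. It sends the $u$-adic filtration to the Hodge filtration, and both
filtrations are complete. On the $j$th graded pieces it is, up to shift, the component
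\[
	t_{q}: \CC(\A)^* \lra \Omega^{q}(\M)[q], \qquad q = p+j,
\]
of \eqref{eq:loops}. In terms of \eqref{eq:forms} we have the usual formula
\begin{equation}\label{eq:tq}
	t_q(\alpha) = \tfrac{1}{q!}\, \alpha(\tr x^q), \qquad x \in \End(\E).
\end{equation}
To see this, recall that the Hochschild--Kostant--Rosenberg equivalence is induced by
$S^1 = B\mathbb Z \to B\Ga$, and its grading by the action of $\Gm$ on $\Ga$ \cite{bzn}. Thus the
automorphism over $L \Spec R$ is the value at $1$ of a one-parameter group $g(s) = \sum g_q s^q$,
naturally in $R$. Here $g_q$ has form degree $q$, and $g_1 = x$ is the derivative of
$\Spec R \to \M$. The identity $g(s+s') = g(s)g(s')$ gives $g_q = x^q/q!$.

\section{Differential forms on the moduli of objects}
\label{sec:forms}

\subsection{Contractions}

Let $a_1,\dots,a_p$ and $b_1,\dots,b_p$ be objects of a proper dg category $\A$. The compositions
$V_b \otimes U_a \to \A(a,b) \otimes \O$ define a morphism
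\[
	c: \bigotimes_{i=1}^p U_{a_i} \otimes \bigotimes_{j=1}^p V_{b_j} \lra W \otimes \O,
	\qquad W = \bigoplus_{\sigma \in S_p} \bigotimes_{j=1}^p \A(a_{\sigma(j)}, b_j).
\]
It is natural in all objects and compatible with permuting them. The key point of this work is that
every functional on the source factors uniquely through $c$.

\begin{prop}\label{prop:contraction}
	Precomposition with $c$ is an equivalence
	\[
		\Hom_k(W, \O(\M)) \overset{\simeq}{\lra}
		\Hom_\M\Bigl(\bigotimes_i U_{a_i} \otimes \bigotimes_j V_{b_j}, \O\Bigr).
	\]
\end{prop}
\begin{proof}
	Let $T = \Gm^p$ act on $a = \bigoplus_i a_i$, with the $i$th basis vector $e_i$ as the weight
	on $a_i$. Let $Z$ be the prestack of exact triangles
	\[
		a \overset{\varphi}{\lra} E \lra C \overset{\psi}{\lra} a[1]
	\]
	with fixed first term. The torus acts on $Z$ through its action on $a$. There are two
	$T$-invariant maps $\pi, \gamma: Z \to \M$, recording $E$ and $C$. A triangle is determined by
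	$(E,\varphi)$, and also by $(C,\psi)$. Thus $Z$ is a linear stack over $\M$ in two ways:
	\[
		\pi: Z \simeq \VV\Bigl(\bigoplus_i U_{a_i}(-e_i)\Bigr) \lra \M, \qquad
		\gamma: Z \simeq \VV\Bigl(\bigoplus_i V_{a_i}[1](e_i)\Bigr) \lra \M.
	\]
	The linear coordinates have weights $e_i$ in the first description and $-e_i$ in the second. Put
	\[
		\G = \bigotimes_j \pi^* V_{b_j}^\vee, \qquad w = (1,\dots,1).
	\]
	We compute $\Gamma(Z,\G)_w$ in both descriptions.

	Lemma \ref{lem:linear} for $\pi$ gives
	\begin{equation}\label{eq:first}
		\Gamma(Z,\G)_w \simeq
		\Gamma\Bigl(\M, \bigotimes_i U_{a_i}^\vee \otimes \bigotimes_j V_{b_j}^\vee\Bigr),
		\qquad \Gamma(Z,\O)_0 \simeq \O(\M).
	\end{equation}

	Applying $\Hom(-,b_j)^\vee$ to the universal triangle, we obtain equivariant triangles
	\begin{equation}\label{eq:triangle}
		\A(a,b_j)^* \otimes \O_Z \lra \pi^* V_{b_j}^\vee \lra \gamma^* V_{b_j}^\vee.
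	\end{equation}
	The first term has total weight $1$ and the last has weight $0$. Their tensor product gives a
	finite filtration of $\G$ with first step
	\[
		\G_0 = \bigotimes_j \A(a,b_j)^* \otimes \O_Z.
	\]
	Every other graded piece is the pullback along $\gamma$ of a perfect complex of total weight less
	than $p$. The coordinates along $\gamma$ have negative total weight. By Lemma \ref{lem:linear}
	for $\gamma$, these pieces therefore have no sections of weight $w$. The same lemma shows that
	$\Gamma(Z,\O)_v = 0$ if $v \ne 0$ has total weight $0$. We conclude that
	\begin{equation}\label{eq:second}
		\Gamma(Z,\G)_w \simeq \Gamma(Z,\G_0)_w \simeq
		\Bigl(\bigotimes_j \A(a,b_j)^*\Bigr)_w \otimes \Gamma(Z,\O)_0 = W^* \otimes \Gamma(Z,\O)_0.
	\end{equation}
	The first arrow in \eqref{eq:triangle} is dual to composition with $\varphi$. Hence, under the
	two identifications \eqref{eq:first}, the equivalence \eqref{eq:second} is precomposition with
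	$c$.
\end{proof}

\subsection{Multiple traces}

Products of the traces $\tr(x^j)/j!$ define a morphism
\[
	\mu: \Sym^p \End(\E) \lra \Phi_p(\A) \otimes \O.
\]
More precisely, to obtain the component indexed by $(m_1,m_2,\dots)$ we symmetrize, divide the $p$
tensor factors into $m_j$ groups of size $j$ for each $j$, and apply composition and $\tr/j!$ to
each group. By \eqref{eq:forms}, precomposition with $\mu$ is a map
\begin{equation}\label{eq:mu}
	\Hom_k(\Phi_p(\A), \O(\M_\A)) \lra \Omega^p(\M_\A)[p].
\end{equation}
Functors preserve composition and traces, so \eqref{eq:mu} is natural in $\A$.

\begin{proof}[Proof of Theorem \ref{thm:forms}(1)]
	We show that \eqref{eq:mu} is an equivalence. In Proposition \ref{prop:contraction}, take the
	end over $a_j = b_j$ for $j = 1,\dots,p$. By \eqref{eq:coend}, we obtain an $S_p$-equivariant
	equivalence
	\begin{equation}\label{eq:permutations}
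		\bigoplus_{\sigma \in S_p} \Hom_k(H_\sigma, \O(\M)) \simeq
		\Hom_\M(\End(\E)^{\otimes p}, \O), \qquad
		H_\sigma = \int^{a_1,\dots,a_p} \bigotimes_j \A(a_{\sigma(j)}, a_j).
	\end{equation}
	The Yoneda lemma identifies $H_\sigma$ with a tensor product of copies of $\CC(\A)$, one for each
	cycle of $\sigma$. The corresponding map $\End(\E)^{\otimes p} \to H_\sigma \otimes \O$ is the
	tensor product, over the cycles, of the maps $\tr(x_j x_{\sigma(j)} x_{\sigma^2(j)} \cdots)$.

	We now take $S_p$-invariants, which can be done on cohomology. The group permutes the summands of
	\eqref{eq:permutations} by conjugation. If $\sigma$ has $m_j$ cycles of length $j$, its
	centralizer is $\prod_j (\mathbb Z/j)^{m_j} \rtimes S_{m_j}$. The coend attached to a $j$-cycle
	is the $j$-fold edgewise subdivision of the cyclic bar construction. So $\mathbb Z/j$ acts on it
	through $S^1$, and hence trivially on its cohomology. The groups $S_{m_j}$ permute the copies of
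	$\CC(\A)$. Therefore the conjugacy class of $\sigma$ contributes
	\[
		\Hom_k\Bigl(\bigotimes_j \Sym^{m_j} \CC(\A), \O(\M)\Bigr)
	\]
	to the invariants. Its map to $\Hom_\M(\Sym^p \End(\E), \O)$ is a nonzero multiple of the
	corresponding component of \eqref{eq:mu}.
\end{proof}

\begin{defi}\label{defi:local}
	Let $\omega$ be a $p$-form on $\M_\A$ and let $e \in \A$. The summand $m_p = 1$ of $\Phi_p(\A)$
	is $\CC(\A)$, so $\omega$ has a component in $\Hom_k(\CC(\A), \O(\M_\A))$. We denote by
	$\omega_e \in \CC(\A)^*$ the result of evaluating this component at the point $e$.
\end{defi}

By \eqref{eq:tq}, we have $t_p(\alpha)_e = \alpha$ for every $e$.

\subsection{Additive forms}

Let $F$ be a contravariant functor from proper dg categories to complexes with $F(0) = 0$. We use
two linearizations of $F$ in the sense of \cite{goodwillie}. For a finite pointed set $S$, put
$\A[S] = \A^{S \setminus \{*\}}$. This is covariant in $S$, by taking direct sums over fibers. It is
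also contravariant in $S$, by pulling back tuples. Choose simplicial models $S^r = (S^1)^{\wedge r}$
of the spheres which are finite in each degree. The first functoriality makes $F(\A[S^r])$
cosimplicial, the second makes it simplicial, and we set
\[
	PF(\A) = \lim_r \; \on{Tot} F(\A[S^r])\,[r], \qquad
	QF(\A) = \colim_r \; |F(\A[S^r])|\,[-r].
\]
The transition maps are the assembly maps, and there are natural maps $PF \to F \to QF$. Both $P$ and
$Q$ are exact in $F$, and $P$ preserves all limits.

The realization of the simplicial prestack $\M_{\A[S^r]}$ is the $r$-fold bar construction of the
commutative monoid $\M_\A$. These bar constructions form its group completion. Hence, for
$F(\A) = \Omega^{p,\cl}(\M_\A)$, the cocycles of $PF(\A)$ are the additive forms of Definition
\ref{defi:additive}. We write $\Omega^{p,\cl}_\add(\M_\A) = PF(\A)$.

\begin{lem}\label{lem:calculus}
	\begin{enumerate}
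		\item If $F$ takes finite products to direct sums, then $PF \simeq F \simeq QF$.
		\item If $F(\A) = H(\A,\A)$, where the bifunctor $H$ vanishes whenever one of its arguments
		is zero, then $PF \simeq 0 \simeq QF$.
	\end{enumerate}
\end{lem}
\begin{proof}
	In case (1), $F(\A[S])$ is the tensor product of $F(\A)$ with the reduced cochains, respectively
	chains, of $S$. In case (2), the assembly map of $F$ factors through the assembly maps in the two
	variables of $H$, by means of the diagonal $S^1 \to S^1 \wedge S^1$. The diagonal is
	null-homotopic, so all transition maps are zero.
\end{proof}

The following contains Theorem \ref{thm:forms}(2).

\begin{thm}\label{thm:additive}
	Let $\A$ be a proper dg category and let $p \ge 1$.
	\begin{enumerate}
		\item The map $\ch_p$ lifts to an equivalence
		$(\CC(\A)_{S^1})^* \simeq \Omega^{p,\cl}_\add(\M_\A)[p]$.
		\item The map $\ch_p$ has a retraction
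		\[
			\rho: \Omega^{p,\cl}(\M_\A)[p] \lra (\CC(\A)_{S^1})^*
		\]
		which lifts the map $\omega \mapsto \omega_0$ of Definition \ref{defi:local}.
	\end{enumerate}
	All of these maps and identifications are natural in $\A$.
\end{thm}
\begin{proof}
	Evaluation at the zero object gives a natural splitting $\O(\M_\A) = k \oplus \widetilde\O(\M_\A)$.
	By Theorem \ref{thm:forms}(1), for every $q \ge 1$ we obtain a natural decomposition
	\[
		\Omega^q(\M_\A)[q] \simeq \CC(\A)^* \oplus F'(\A).
	\]
	The first summand is included by $t_q$, and the projection onto it is $\omega \mapsto \omega_0$.
	The functor $F'$ is a retract of a finite sum of diagonals of the bifunctors
	\[
		\Hom_k(\CC(\A), \widetilde\O(\M_\B)) \quad \text{and} \quad
		\Hom_k(\CC(\A) \otimes \CC(\B)^{\otimes s}, \O(\M_\B)), \quad s \ge 1.
	\]
	These vanish if $\A = 0$ or $\B = 0$. By Lemma \ref{lem:calculus}(2), the maps $Pt_q$ and $Qt_q$
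	are equivalences.

	Now consider the finite stages of the filtered map $\ch_p$:
	\[
		C_N(\A) = \CC(\A)^*[u]/u^N \lra D_N(\A) = (F^p/F^{p+N}) \DR(\M_\A)[2p].
	\]
	Their graded pieces are shifts of $t_p, \dots, t_{p+N-1}$. By exactness, $P$ and $Q$ take these
	maps to equivalences. Lemma \ref{lem:calculus}(1) applies to $C_N$, so that
	\[
		PD_N \simeq C_N \simeq QD_N,
	\]
	compatibly in $N$. Since $P$ preserves limits, the first equivalence proves (1). The second lets
	us define
	\[
		\rho: \lim_N D_N \lra \lim_N QD_N \simeq \lim_N C_N.
	\]
	By construction $\rho \circ \ch_p \simeq \on{id}$. For $N = 1$, the map $D_1 \to QD_1$ kills $F'$,
	so it is the projection $\omega \mapsto \omega_0$.
\end{proof}

\section{Absolute Calabi-Yau structures}
\label{sec:absolute}

It remains to compare the two nondegeneracy conditions. Let $\omega$ be a $(2-n)$-shifted $2$-form on
$\M_\A$. At a point $E \in \A$ it defines a pairing $\End(E) \otimes \End(E) \to k[-n]$. By Theorem
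\ref{thm:forms}(1) and the cyclicity of the trace, this pairing is, up to a universal nonzero factor,
\begin{equation}\label{eq:shape}
	x \otimes y \mapsto \omega_E(\tr(xy)) + \psi_E(\tr x, \tr y)
\end{equation}
for some functional $\psi_E$ on $\Sym^2 \CC(\A)$. The next two lemmas deal with the second term and
with the dependence on $E$.

\begin{lem}\label{lem:block}
	Let $E = e \oplus a \oplus b$. The pairing defined by $\omega$ pairs the summand $\A(a,b)$ of
	$\End(E)$ only with the summand $\A(b,a)$. On these summands it is the pairing
	\eqref{eq:pairing} defined by $\omega_E$.
\end{lem}
\begin{proof}
	Let $\Gm^2$ act on $E$ by scaling $a$ and $b$. Composition is equivariant and the trace is
	invariant. Hence \eqref{eq:shape} pairs opposite weight spaces of $\End(E)$, and its second term
	only involves the weight $0$. The summands $\A(a,b)$ and $\A(b,a)$ are the weight spaces for two
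	opposite nonzero weights.
\end{proof}

\begin{lem}\label{lem:homotopy}
	For $e, c \in \A$, there is a canonical homotopy $\omega_{e \oplus c \oplus c[1]} \simeq \omega_e$.
\end{lem}
\begin{proof}
	Let $t$ be the coordinate on $\mathbb A^1$. The family $e \oplus \on{cone}(t \cdot \on{id}_c)$ is
	equivariant for the scaling action, so it defines a map $\mathbb A^1/\Gm \to \M_\A$. Its values
	at $1$ and $0$ are $e$ and $e \oplus c \oplus c[1]$. Both evaluation maps $\O(\M_\A) \to k$ are
	therefore identified with the pullback to $\O(\mathbb A^1/\Gm) = k$.
\end{proof}

The identifications in both lemmas are compatible with functors $\A \to \B$. Indeed, a functor
preserves the torus action and the family used in their proofs.

\begin{proof}[Proof of Theorem \ref{thm:main}]
	Let $\alpha$ be a Calabi-Yau structure. By \eqref{eq:tq}, the form underlying $\ch_2(\alpha)$ is a
	nonzero multiple of $\alpha(\tr(xy))$. For every $R$, the induced map
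	$\Hom(E,E') \to \Hom(E',E)^\vee[-n]$ is an equivalence for $E,E' \in \A$. By exactness it is an
	equivalence for all $E,E' \in \Perf_{\A \otimes R}$. Thus $\ch_2(\alpha)$ is symplectic.

	Conversely, let $\omega$ be symplectic and let $a,b \in \A$. Put $c = a \oplus b$ and
	$E = c \oplus c[1]$. The form $\omega$ is nondegenerate at $E$. By Lemma \ref{lem:block}, the
	pairing of $\A(a,b)$ with $\A(b,a)$ defined by $\omega_E$ is perfect. By Lemma
	\ref{lem:homotopy}, this is also the pairing defined by $\omega_0$. As $\omega_0$ underlies
	$\rho(\omega)$, we conclude that $\rho(\omega)$ is a Calabi-Yau structure.

	Nondegeneracy is a condition on connected components, and we have shown that both $\ch_2$ and
	$\rho$ preserve it. Since $\rho \circ \ch_2 \simeq \on{id}$, this proves (2). It also shows that
	$\ch_2(\alpha)$ is nondegenerate if and only if $\alpha$ is. Hence (1) follows from Theorem
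	\ref{thm:additive}(1).

	For (3), let $\omega$ be symplectic on an open and closed substack containing $e \in \A$. Extend
	it by zero to a closed form on $\M_\A$. Let $s: \M_\A \to \M_\A$ be the map
	$E \mapsto e \oplus E$. Its derivative $\End(E) \to \End(e \oplus E)$ preserves products and
	traces, so that $(s^*\omega)_0 \simeq \omega_e$. Since $\mathbb A^1$ is connected, the substack
	contains all points $e \oplus c \oplus c[1]$. Applying Lemmas \ref{lem:block} and
	\ref{lem:homotopy} at these points, we see that $\omega_e$ is nondegenerate. Thus
	$\rho(s^*\omega)$ is a Calabi-Yau structure.
\end{proof}

\section{Relative Calabi-Yau structures}
\label{sec:relative}

Let $f: \A \to \B$ be a functor of proper dg categories, and let $\CC(\B,\A)$ be the cofiber of
$\CC(\A) \to \CC(\B)$. A morphism $\CC(\B,\A) \to k[1-n]$ consists of a trace on $\B$ and a
null-homotopy of its restriction to $\A$. It gives a sequence of $\A$-bimodules
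\begin{equation}\label{eq:relcy}
	\A(a,b) \lra \B(fa,fb) \lra \A(b,a)^*[1-n]
\end{equation}
together with a null-homotopy of the composite. The structures in Theorem \ref{thm:relative}(1) are
the following (cf.\ \cite[5.3]{toen}, \cite[\S 4.1]{bd1}).

\begin{defi}\label{defi:relcy}
	An $n$-dimensional {\em relative right Calabi-Yau structure on $f$ which restricts to a
	Calabi-Yau structure on $\B$} is a morphism
	\[
		\alpha: \CC(\B,\A)_{S^1} \lra k[1-n]
	\]
	such that the induced trace on $\B$ is an $(n-1)$-dimensional right Calabi-Yau structure and
	\eqref{eq:relcy} is a fiber sequence for all $a,b \in \A$.
\end{defi}

On the geometric side, consider a cocycle $\eta = (\omega,h)$ of degree $3-n$ in the fiber of
\[
	\Omega^{2,\cl}(\M_\B) \lra \Omega^{2,\cl}(\M_\A).
\]
It gives a sequence of perfect complexes on $\M_\A$
\begin{equation}\label{eq:lagrangian}
	\End(\E) \lra \End(f\E) \lra \End(\E)^\vee[1-n]
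\end{equation}
together with a null-homotopy of the composite. If $\omega$ is symplectic and \eqref{eq:lagrangian} is
a fiber sequence, then $h$ is a {\em Lagrangian structure} \cite{ptvv}. An {\em additive} pair is
defined in the same way, using the fiber of
$\Omega^{2,\cl}_\add(\M_\B) \to \Omega^{2,\cl}_\add(\M_\A)$.

\begin{proof}[Proof of Theorem \ref{thm:relative}]
	Theorem \ref{thm:additive} is natural in the category, so we may pass to fibers. We find that
	$\ch_2$ identifies the space of morphisms $\CC(\B,\A)_{S^1} \to k[1-n]$ with the space of
	additive cocycles $\eta$. Further, $\rho$ is a retraction defined on all cocycles $\eta$. As in
	the absolute case, it suffices to show that $\ch_2$ and $\rho$ preserve nondegeneracy. The
	conditions on $\B$ and $\M_\B$ are matched by Theorem \ref{thm:main}.

	Let $\alpha$ be as in Definition \ref{defi:relcy} and let $\eta = \ch_2(\alpha)$. By
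	\eqref{eq:tq}, the sequence \eqref{eq:lagrangian} at $E \in \M_\A(R)$ is obtained by extending
	\eqref{eq:relcy} to $\Perf_{\A \otimes R}$ and evaluating at $(E,E)$. It is therefore a fiber
	sequence.

	Conversely, let $\eta$ be a Lagrangian pair. For $E \in \A$, evaluation at the points $E$ and
	$fE$ as in Definition \ref{defi:local} gives a morphism $\eta_E: \CC(\B,\A) \to k[1-n]$. The
	morphism underlying $\rho(\eta)$ is $\eta_0$. Given $a,b \in \A$, take $E = c \oplus c[1]$ with
	$c = a \oplus b$. The sequence \eqref{eq:lagrangian} at $E$ is a fiber sequence. Together with its
	null-homotopy, it decomposes into weight spaces for the torus scaling $a$ and $b$. We apply Lemma
	\ref{lem:block} compatibly to $E$ and $fE$. It shows that the summand starting with $\A(a,b)$ is
	the sequence \eqref{eq:relcy} defined by $\eta_E$, which is therefore a fiber sequence. Lemma
	\ref{lem:homotopy}, applied compatibly to $c$ and $fc$, gives $\eta_E \simeq \eta_0$. Hence
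	$\rho(\eta)$ satisfies Definition \ref{defi:relcy}.
\end{proof}

\section{Applications}
\label{sec:app}

\subsection{Uniqueness of symplectic structures}

\begin{cor}\label{cor:unique}
	Let $\A$ be a proper dg category which admits an $n$-dimensional right Calabi-Yau structure, and
	assume $\HH^i(\A) = 0$ for $i < 0$. Then the space of additive $(2-n)$-shifted symplectic
	structures on $\M_\A$ is discrete, and it is a torsor under $\HH^0(\A)^\times$.
\end{cor}
\begin{proof}
	The complex $\CC(\A)^*[-n]$ computes bimodule maps $\A \to \A^*[-n]$. The given structure
	identifies it with the Hochschild cochain complex, and the nondegenerate traces with the units of
	$\HH^0(\A)$. By assumption, the space of cocycles of degree $0$ is discrete. It therefore agrees
	with its homotopy fixed points for the circle. Now apply Theorem \ref{thm:main}(1).
\end{proof}

For a smooth projective Calabi-Yau variety of dimension $n$, the additive $(2-n)$-shifted symplectic
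structures thus correspond exactly to the volume forms, with no further choice of closure data.

\subsection{Algebraic geometry}

For a proper $k$-scheme $X$, the category $\Perf(X)$ is proper. Its moduli of objects $\M_X$ is the
stack of perfect complexes on $X$. We obtain converses to the existence theorems of \cite{ptvv} and
\cite{calaque} for this stack.

\begin{cor}\label{cor:varieties}
	\begin{enumerate}
		\item Let $X$ be a proper $k$-scheme with dualizing complex $\omega_X^\bullet$. Then $\M_X$
		admits a $(2-n)$-shifted symplectic structure if and only if
		$\omega_X^\bullet \simeq \O_X[n]$.
		\item Let $g: X \to Y$ be a morphism of connected smooth projective varieties. The map
		$g^*: \M_Y \to \M_X$ is Lagrangian for some shifted symplectic structure on $\M_X$ if and only
		if there is a trivialization $\O_X \cong \omega_X$ for which
		\begin{equation}\label{eq:geometric}
			\O_Y \lra Rg_*\O_X \cong Rg_*\omega_X \lra \omega_Y[\dim Y - \dim X]
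		\end{equation}
		is part of an exact triangle. For a closed embedding of positive codimension, this holds if
		and only if $X$ is an anticanonical divisor.
	\end{enumerate}
\end{cor}
\begin{proof}
	An equivalence as in (1) is an $\O$-orientation in the sense of \cite{ptvv}. A null-homotopy
	making \eqref{eq:geometric} a fiber sequence is a nondegenerate boundary structure in the sense of
	\cite{calaque}. Those papers show that such data induce symplectic, respectively Lagrangian,
	structures on the stacks of maps to $\Perf$.

	Suppose that $\M_X$ is $(2-n)$-shifted symplectic. Theorem \ref{thm:main} and Grothendieck duality
	give equivalences
	\[
		\Hom(a,\O_X[n]) \simeq \Hom(\O_X,a)^* \simeq \Hom(a,\omega_X^\bullet),
	\]
	natural in $a \in \Perf(X)$. Perfect complexes compactly generate the derived category, so
	$\O_X[n] \simeq \omega_X^\bullet$.

	Suppose that $g^*$ is Lagrangian. By Theorem \ref{thm:relative}, the functor
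	$g^*: \Perf(Y) \to \Perf(X)$ has a relative Calabi-Yau structure. As we just saw, its trace on
	$\Perf(X)$ has dimension $\dim X$ and trivializes $\omega_X$. For $b = \O_Y$, the fiber sequence
	\eqref{eq:relcy} is obtained by applying $\Hom(a,-)$ to \eqref{eq:geometric}, naturally in $a$.
	Hence \eqref{eq:geometric} is a fiber sequence.

	Finally, for a closed embedding of codimension $r \ge 1$, the condition identifies the ideal sheaf
	of $X$ with $\omega_Y[r-1]$. So $r = 1$ and $X$ is anticanonical. For an anticanonical divisor,
	the condition holds by adjunction.
\end{proof}

\subsection{Categories of finite type}

Let $\A$ be a dg category of finite type, not necessarily proper. Let $\M^{\rm ps}_\A$ be its stack of
pseudo-perfect modules \cite{tva}, which is the moduli stack used in \cite{bd1,bd2}. Let $\P$ be the
dg category of pseudo-perfect $\A$-modules. A left Calabi-Yau structure on $\A$ induces a symplectic
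structure on $\M^{\rm ps}_\A$ \cite{bd2} and a right Calabi-Yau structure on $\P$ \cite{bd1}. The
first of these conclusions implies the second.

\begin{cor}\label{cor:finitetype}
	Every $(2-n)$-shifted symplectic structure on $\M^{\rm ps}_\A$ determines an $n$-dimensional right
	Calabi-Yau structure on $\P$.
\end{cor}
\begin{proof}
	Since $\A$ is smooth, pseudo-perfect modules are perfect. Hence $\P$ is proper, and
	$\Perf_{\P \otimes R} \to \Perf_{\A \otimes R}$ is fully faithful with values in pseudo-perfect
	modules. The resulting map $\M_\P \to \M^{\rm ps}_\A$ is an equivalence on tangent complexes.
	Pull back the symplectic structure and apply Theorem \ref{thm:main}(2).
\end{proof}

In general one cannot go further and recover a left Calabi-Yau structure on $\A$.

\begin{exa}\label{exa:higman}
	Let $H$ be Higman's group \cite{higman}. It is infinite, has no nontrivial finite quotient, and
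	has a finite acyclic classifying space \cite{dv}. The group algebra $\A = kH$ is therefore of
	finite type. Finitely generated linear groups are residually finite, so every finite-dimensional
	representation of $H$ over a field is trivial. By acyclicity, every local system of perfect
	complexes on $BH$ over a field is constant, and its endomorphisms are those of its fiber. The map
	$\M_k \to \M^{\rm ps}_\A$ is thus \'etale and an equivalence on field-valued points, so it is an
	equivalence. In particular, $\M^{\rm ps}_\A$ is $2$-shifted symplectic. A left Calabi-Yau
	structure on $kH$ would have dimension $0$, since $\P = \Perf_k$. It would then give
	$H^0(H,kH) \ne 0$, which is false for an infinite group.
\end{exa}

\end{document}
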